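\documentclass[11pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{maintheorem}{Theorem~\ref{theorem:ball}}
\newtheorem*{cubetheorem}{Theorem~\ref{theorem:cube}}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\F}{{\mathcal F}}
\newcommand{\X}{{\mathcal X}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\conv}{\operatorname{conv}}

\title[Suboptimality of lattices]{Suboptimality of lattices for norms
arbitrarily close to the Euclidean norm}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Lattices are conjectured to be suboptimal for sphere packing in all high
dimensions. We prove that they are exponentially suboptimal for arbitrarily
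small perturbations of the sphere: for $0<\varepsilon\le 1/10$, some symmetric
convex body lying between the balls of radii $1$ and $1+\varepsilon$ in $\R^n$
has a packing by translates that is $(1+\varepsilon)^{n-o(n)}$ times as dense
as its best lattice packing. A factor greater than $(1+\varepsilon)^n$ would
prove the conjecture itself. We also show that the largest such factor among
all convex bodies is $2^{n-o(n)}$, by constructing a body whose packing density
is $2^{-o(n)}$ and whose lattice packing density is $2^{-n+o(n)}$. Both results
remain true when lattices are replaced by periodic packings with any prescribed
subexponential number of bodies per unit cell.
\end{abstract}

\maketitle

\section{Introduction}

A basic unsolved question in the geometry of numbers is whether the densest
packings in high dimensions come from lattices. Let $K\subset\R^n$ be a convex
body that is symmetric about the origin, and let $\delta(K)$ be the greatest
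density of a packing of $\R^n$ by translates of $K$. Let $\delta_m(K)$ be the
supremum of the densities when the centers are required to form a union of at
most $m$ cosets of a lattice. Thus $\delta_1(K)$ is the lattice packing density.
It is well known that $\delta_m(K)\to\delta(K)$ as $m\to\infty$. The question is
how much is lost by keeping $m$ small.

The case of greatest interest is the Euclidean unit ball $B$. Its lattice
packing density is known for $n\le 8$ by classical work (see \cite{CS}), for
$n=24$ by Cohn and Kumar \cite{CK}, and for $n=9$ by Dutour Sikiri\'c and van
Woerden \cite{DW}. The density $\delta(B)$ is known for $n=1,2,3,8,24$ (see
\cite{Ha,Vi,CKMRV}), and each time it equals $\delta_1(B)$. Nevertheless, it is
conjectured that
\begin{equation}\label{eq:conjecture}
\delta(B)>\delta_1(B)\qquad\text{for all sufficiently large $n$};
\end{equation}
see the introduction to \cite{CK}. Torquato and Stillinger \cite{TS} go further
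and suggest that the best packings in high dimensions are disordered.

The inequality \eqref{eq:conjecture} has not been established in a single
dimension. In $\R^{10}$ the best packing known is not a lattice \cite{CS}, but
the densest lattice there has not been determined. Upper bounds that exploit the
lattice structure, such as Zubrilina's \cite{Zu}, give improvements in small
dimensions but have not separated the two densities. In high dimensions the
record packings are in fact lattices, due to Klartag \cite{Kl} and refined in
\cite{GGS}.

For other convex bodies, the classical theorems favor lattices. Rogers \cite{R}
proved that $\delta(K)=\delta_1(K)$ in the plane, and Venkov \cite{Ve} and
McMullen \cite{M} proved that $\delta(K)=1$ implies $\delta_1(K)=1$ in every
dimension. Bezdek and Kuperberg \cite{BK} found packings of ellipsoids that beat
every lattice, but they use rotated copies. See \cite[Chapter~1]{BMP} for a
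survey of these questions.

In this paper we show that lattices lose by an exponential factor for bodies
that are as nearly round as one likes. (The theorems carry the numbers they
receive where they are proved.)

\begin{maintheorem}
Let $n$ be sufficiently large, let $m\ge1$, and let $1<\lambda\le 11/10$. There
is a symmetric convex body $K$ with $B\subseteq K\subseteq\lambda B$ such that
\[
\frac{\delta(K)}{\delta_m(K)}\ \ge\
\lambda^n\exp\bigl(-300\,n^{2/3}\log^{1/3}(mn)\bigr).
\]
\end{maintheorem}

Here and below, ``sufficiently large'' means larger than an absolute constant.
Taking $m=1$ shows that in every high dimension, the analogue of
\eqref{eq:conjecture} holds for a body within distance $O((\log n/n)^{1/3})$ of
the ball. If instead $\lambda=1+\varepsilon$ is fixed, then for an absolute
constant $c>0$ and all large $n$, we obtain a body whose periodic packings with
at most $e^{c\varepsilon^3n}$ bodies per unit cell all fall short of the optimum
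by a factor of at least $(1+\varepsilon)^{n/2}$. Its densest packings therefore
have exponentially large unit cells, if they are periodic at all.

We do not prove \eqref{eq:conjecture} for the ball itself. However, the main term
$\lambda^n$ cannot be increased without doing so. For every $K$ between $B$ and
$\lambda B$ one has
\begin{equation}\label{eq:ceiling}
\frac{\delta(K)}{\delta_1(K)}\le\lambda^n\,\frac{\delta(B)}{\delta_1(B)}
\end{equation}
(see Section~\ref{section:notation}), so a ratio greater than $\lambda^n$ would
give $\delta(B)>\delta_1(B)$.

Our second result determines how badly lattices can do for an arbitrary convex
body. The Minkowski--Hlawka theorem \cite{Hl} gives $\delta_1(K)\ge2^{-n}$, and
of course $\delta(K)\le1$. Both extremes can occur for the same body, up to
subexponential factors. Let $Q=[-1,1]^n$.

\begin{cubetheorem}
Let $n$ be sufficiently large, and let $m$ and $L$ be positive integers with
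$12L^6\log(mn)\le n$. There is a symmetric polytope $K$ with
$Q\subseteq K\subseteq 2Q$ such that
\[
\delta(K)\ge\tfrac12(41L)^{-n/L}
\qquad\text{and}\qquad
\delta_m(K)\le 60\cdot2^{-n}(41L)^{n/L}.
\]
\end{cubetheorem}

Whenever $\log m=o(n)$ we can let $L\to\infty$, which gives
$\delta(K)=2^{-o(n)}$ and $\delta_m(K)=2^{-n+o(n)}$. In particular,
\[
\sup_{K\subset\R^n}\frac{\delta(K)}{\delta_1(K)}=2^{n-o(n)}.
\]
Allowing nonsymmetric bodies does not change this supremum, because $K$ and
$K-K$ have the same ratio. Thus the Venkov--McMullen theorem has no analogue for
bodies that tile only up to a subexponential factor.

The obvious obstacle to Theorem~\ref{theorem:ball} is that $\delta_1(B)$ is not
known even to within an exponential factor. We avoid it by building $K$ out of a
nearly optimal packing of balls, whatever that packing may be. The unknown
density then appears in both the upper and the lower bound, and it cancels.

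Several ingredients are borrowed. Defeating every member of a finite net with one
random convex body is a method that goes back to Gluskin \cite{Gl}, and
constructions of bodies with extremal \emph{covering} density have recently
appeared in \cite{O}. Passing to a random sublattice of prime index is familiar
from proofs of the Minkowski--Hlawka theorem (see \cite{Lo}). Shrinking the cells
of a Voronoi tiling to isolate them is the device of Larman and Rogers \cite{LR}.
Confining a set to a bounded region, and then to near a level set, so that it
avoids patterns that a group cannot avoid is in the spirit of Behrend \cite{Be}.
Section~\ref{section:cube} also uses Blichfeldt's principle \cite{Bl}. The
standard facts we quote are stated in Appendix~\ref{appendix:background}, and no
computer calculations are needed.

\section{Outline of proof}

We describe the case $m=1$. Let $X_0$ be a nearly densest lattice with minimal
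distance at least $1$, and let $S$ be the set of its nonzero vectors of length at
most $\lambda$. Choose polynomially many Gaussian vectors $g_i$, and call
$y\in S$ \emph{balanced} if none of the inner products $\langle y,g_i\rangle$ is
unusually large. The body $K$ is obtained from $\lambda B$ by slicing off a small
cap at each balanced vector.

We first show that the slicing is of almost no use to lattices. A lattice that
is appreciably too dense for $\lambda B$ has many vectors in $\lambda B$. To
avoid $K$, each of them must lie in a removed cap, and hence near a balanced
vector. But among many well-separated vectors, a Gaussian vector is likely to
have a large inner product with one. The chance that all the $g_i$ fail is so
small that we can take a union bound over a net of all lattices.

We then show that other packings can take full advantage of the slicing. Cut
space into round cells of moderately large radius. Nearly every point of a cell
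has small inner products with all the $g_i$, when measured from the center of the
cell. If we keep only those points of $X_0$, and discard the points near the cell
walls, then every short difference that remains is balanced. The result is a
packing for $K$ with nearly the density of $X_0$, which is $\lambda^n$ times what
lattices can achieve for $\lambda B$.

\section{Notation}\label{section:notation}

Logarithms are natural, $|x|$ is the Euclidean norm, and $|\Lambda|$ is the
covolume of a lattice $\Lambda$. A set $X\subset\R^n$ is \emph{$m$-periodic} if
it is a union of $m'$ distinct cosets of a lattice $\Lambda$, with
$1\le m'\le m$. Its number of points per unit volume is
$\rho(X)=m'/|\Lambda|$. A \emph{difference} of $X$ is an element of $X-X$.

We call $X$ \emph{$K$-separated} if no nonzero difference of $X$ lies in the
interior of $K$. Equivalently, the bodies $x+K/2$ with $x\in X$ form a packing.
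In particular, $X$ is $B$-separated if distinct points are at distance at least
$1$. Let $d_m(K)$ be the supremum of $\rho(X)$ over all $K$-separated
$m$-periodic sets, and let $d(K)=\sup_m d_m(K)$. Then
\begin{equation}\label{eq:delta}
\delta_m(K)=2^{-n}\vol(K)\,d_m(K)
\qquad\text{and}\qquad
\delta(K)=2^{-n}\vol(K)\,d(K).
\end{equation}
Thus $\delta(K)/\delta_m(K)=d(K)/d_m(K)$, and no volumes need to be computed.

The functions $d_m$ and $d$ are nonincreasing under inclusion, and
$d_m(\lambda K)=\lambda^{-n}d_m(K)$. These two facts imply \eqref{eq:ceiling}.
The lattice $\Z^n$ shows that $d_m(B)\ge1$.

Throughout the paper $n$ is sufficiently large, and we set
\[
\ell=\log(mn)\qquad\text{and}\qquad M=2(mn)^5.
\]

\section{A finite list of competitors}\label{section:net}

In this section we reduce upper bounds for $d_m(K)$ to a statement about finitely
many periodic sets. Let $\X$ be the collection of all $B$-separated $m$-periodic
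sets $X$ with $\rho(X)\ge2^{-n}$.

\begin{lemma}\label{lemma:net}
There is a subset $\F\subset\X$ with at most $\exp((mn)^5)$ elements and the
following property. For each $X\in\X$ there is an $X'\in\F$ such that
$\rho(X')\ge\rho(X)/2$ and every difference of $X'$ of length at most $2\sqrt n$
is within distance $1/n$ of a difference of $X$.
\end{lemma}

\begin{proof}
Let $X\in\X$ consist of $m'$ cosets of $\Lambda$. Then $|\Lambda|\le2^nm$, and
nonzero vectors of $\Lambda$ have length at least $1$. Choose a basis of
$\Lambda$ whose lengths have product at most $2^{n^2}|\Lambda|$, and let $A$ be
the matrix with these columns. Set $R=2^{n^2+n}m$. Since each basis vector has
length at least $1$, the entries of $A$ are at most $R$ in absolute value. By
Cramer's rule and Hadamard's inequality, so are those of $A^{-1}$. Both matrices
therefore have operator norm at most $nR$. Write
\[
X=\bigcup_{a=1}^{m'}A(t_a+\Z^n),\qquad t_a\in[0,1)^n,
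\]
and fix one such description of each $X\in\X$.

Let $\tau=1/(2n^4R)$, and divide $\R$ into half-open intervals of length $\tau$.
Put two sets in the same class if they have the same $m'$ and corresponding
entries of $A,t_1,\dots,t_{m'}$ lie in the same intervals. Let $\F$ contain one
set from each class. The number of classes is at most $m(3R/\tau)^{n^2+mn}$. Its
logarithm is $O((n^2+mn)(n^2+\log m))$, which is less than $(mn)^5$ for large
$n$.

Let $X'\in\F$ be in the class of $X$, with parameters $A'$ and $t'_a$. Then
$A=(I+E)A'$, where $E=(A-A')(A')^{-1}$ has norm at most
$n\tau\cdot nR=1/(2n^2)$. It follows that $|\det A|\ge|\det A'|/2$, so
$\rho(X')\ge\rho(X)/2$. Given a difference $y'=A'(t'_a-t'_b+u)$ of $X'$ with
$u\in\Z^n$, let $y=A(t_a-t_b+u)$. Then
\[
y-y'=Ey'+A\bigl((t_a-t'_a)-(t_b-t'_b)\bigr).
\]
If $|y'|\le2\sqrt n$, this vector has length at most
$n^{-3/2}+n^{-5/2}\le1/n$.
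\end{proof}

We fix $\F$ from now on. It depends only on $m$ and $n$, and it satisfies
\begin{equation}\label{eq:union}
|\F|\,2^{-M}\le\exp\bigl((1-2\log2)(mn)^5\bigr)<\frac14 .
\end{equation}

\begin{proposition}\label{prop:criterion}
Let $K$ be a symmetric convex body with $B\subseteq K\subseteq2\sqrt n\,B$, and
let $\rho_0\ge2^{-n}$. If every $X'\in\F$ with $\rho(X')\ge\rho_0$ has a nonzero
difference in $K$, then $d_m(K)\le15\rho_0$.
\end{proposition}

\begin{proof}
Suppose $Y$ is $m$-periodic and $K$-separated with $\rho(Y)>15\rho_0$, and let
$X=(1+2/n)Y$. Then $\rho(X)>15e^{-2}\rho_0>2\rho_0$, and $X\in\X$. The set $X'$
given by Lemma~\ref{lemma:net} has $\rho(X')\ge\rho_0$, so it has a nonzero
difference $y'\in K$. Some difference $y$ of $X$ is within $1/n$ of $y'$, and
$y\ne0$ because $|y'|\ge1$. Now
\[
y\in K+\tfrac1nB\subseteq\bigl(1+\tfrac1n\bigr)K,
\]
which is impossible because $X$ is $(1+2/n)K$-separated.
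\end{proof}

\section{Slicing the ball}\label{section:slicing}

Fix $\lambda$ with $1<\lambda\le11/10$, and set
\[
k=n^{2/3}\ell^{1/3},\qquad N=\lceil e^k\rceil,\qquad t=\frac{\sqrt k}{10}.
\]
If $k>n/280$, then $\lambda^ne^{-300k}<1$ and Theorem~\ref{theorem:ball} holds
with $K=B$. In this section and the next we therefore assume that $k\le n/280$.
Equivalently,
\begin{equation}\label{eq:range}
k\ge280^2\,\ell .
\end{equation}

\subsection{Definition of the body}

Choose a $B$-separated $m$-periodic set $X_0$ with $\rho(X_0)\ge d_m(B)/2$, and
let $\Lambda_0$ be its lattice. Define
\[
S=\{y\in X_0-X_0: 0<|y|\le\lambda\}.
\]
This set is finite and symmetric, and its elements have length at least $1$.

Let $g_1,\dots,g_M$ be independent standard Gaussian vectors in $\R^n$. Call
$y\in S$ \emph{balanced} if $|\langle y,g_i\rangle|<t$ for every $i$, and define
the random body
\begin{equation}\label{eq:body}
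K=\{x\in\lambda B:\langle x,y\rangle\le|y|^2
\text{ for all balanced $y\in S$}\}.
\end{equation}
It is convex and symmetric. It contains $B$, since
$\langle x,y\rangle\le|y|\le|y|^2$ for $x\in B$ and $y\in S$. No balanced vector
lies in its interior.

For $v\in\R^n$, let
\[
S(v)=\{y\in S:|y-v|^2\le0.21\}.
\]
Note that $S(v)$ does not depend on $g_1,\dots,g_M$.

\begin{lemma}\label{lemma:caps}
Each set $S(v)$ has at most $m^2$ elements. If $v\in\lambda B$ and $S(v)$
contains no balanced vector, then $v\in K$.
\end{lemma}

\begin{proof}
The set $X_0-X_0$ is a union of at most $m^2$ cosets of $\Lambda_0$. Distinct
points in one coset are at distance at least $1$, and $2\sqrt{0.21}<1$. Thus each
coset contributes at most one element to $S(v)$.

If $v\in\lambda B$ and $v\notin K$, then $\langle v,y\rangle>|y|^2$ for some
balanced $y$. For that $y$,
\[
|v-y|^2=|v|^2-2\langle v,y\rangle+|y|^2<\lambda^2-|y|^2\le\lambda^2-1\le0.21,
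\]
so $y\in S(v)$.
\end{proof}

\subsection{Dense periodic sets have many short differences}

The next lemma compares an arbitrary periodic set with the unknown optimum
$d_m(B)$.

\begin{lemma}\label{lemma:crowded}
Let $X$ be a $B$-separated $m$-periodic set with
\[
\rho(X)>4mN\lambda^{-n}d_m(B).
\]
Then some point of $X$ has at least $N$ other points of $X$ at distance less than
$\lambda$.
\end{lemma}

\begin{proof}
Suppose not, and write $X=\bigcup_{a=1}^{m'}(x_a+\Lambda)$. Then there are fewer
than $mN$ triples $(a,b,w)$ with $w\in\Lambda$ and
\begin{equation}\label{eq:triple}
0<|x_a-x_b+w|<\lambda .
\end{equation}
Let $p$ be a prime with $2mN<p\le4mN$. Choose a homomorphism
$\varphi\colon\Lambda\to\Z/p\Z$ and residues $r_1,\dots,r_{m'}\in\Z/p\Z$
uniformly and independently, and set
\[
Y=\{x_a+u: 1\le a\le m',\ u\in\Lambda,\ \varphi(u)=r_a\}.
\]
Two distinct points of $Y$ at distance less than $\lambda$ give a triple
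satisfying \eqref{eq:triple} and $\varphi(w)=r_a-r_b$.

For each triple satisfying \eqref{eq:triple}, the latter equation has probability
$1/p$. This is clear if $a\ne b$. If $a=b$, then $0<|w|<\lambda<p$, so
$w\notin p\Lambda$ and $\varphi(w)$ is uniformly distributed. Furthermore,
$\varphi=0$ with probability $p^{-n}$. Because $mN/p+p^{-n}<1$, there is a choice
for which $\varphi$ is surjective and $Y$ is $\lambda B$-separated. Then $Y$
consists of $m'$ cosets of $\ker\varphi$, and
\[
\frac{\rho(X)}{p}=\rho(Y)\le d_m(\lambda B)=\lambda^{-n}d_m(B).
\]
This contradicts the hypothesis.
\end{proof}

\subsection{The upper bound}

\begin{lemma}\label{lemma:gaussian}
Let $V\subset\lambda B$ be a $B$-separated set of $N$ points, and let $g$ be a
standard Gaussian vector. With probability at least $1/2$, there is a $v\in V$
such that $\langle y,g\rangle\ge t$ for all $y\in S(v)$.
\end{lemma}

\begin{proof}
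Let $G=\max_{v\in V}\langle v,g\rangle$, and let $\xi_v$ for $v\in V$ be
independent standard normal variables. For distinct $v,v'\in V$,
\[
\E\langle v-v',g\rangle^2\ge1=\E\bigl((\xi_v-\xi_{v'})/\sqrt2\bigr)^2 .
\]
Since $k\ge n^{2/3}$ is large, the Sudakov--Fernique inequality gives
\[
\E G\ge\frac1{\sqrt2}\,\E\max_{v\in V}\xi_v\ge0.9\sqrt k .
\]
As a function of $g$, the maximum $G$ is $\lambda$-Lipschitz, so its variance is
at most $1.21$. By Chebyshev's inequality, $G<0.8\sqrt k$ with probability at
most $121/k\le1/4$.

Next, Lemma~\ref{lemma:caps} shows that there are at most $Nm^2$ pairs $(v,y)$
with $v\in V$ and $y\in S(v)$. For each of them $\langle v-y,g\rangle$ is a
centered Gaussian of variance at most $0.21$, so it exceeds $0.7\sqrt k$ with
probability at most $e^{-7k/6}$. By \eqref{eq:range} we have $m^2\le e^{k/12}$.
The probability that this happens for some pair is therefore at most
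\[
2e^k\cdot e^{k/12}\cdot e^{-7k/6}=2e^{-k/12}\le\frac14 .
\]

Outside these two events, let $v$ attain the maximum $G$. Then every $y\in S(v)$
satisfies $\langle y,g\rangle\ge0.8\sqrt k-0.7\sqrt k=t$.
\end{proof}

\begin{proposition}\label{prop:upper}
With probability greater than $3/4$,
\[
d_m(K)\le75\,mN\lambda^{-n}d_m(B).
\]
\end{proposition}

\begin{proof}
Let $\rho_0=5mN\lambda^{-n}d_m(B)$, which is at least $2^{-n}$. Consider
$X'\in\F$ with $\rho(X')\ge\rho_0$. By Lemma~\ref{lemma:crowded}, there is an
$x\in X'$ such that $X'-x$ contains a set $V$ of $N$ nonzero points in
$\lambda B$. This set is $B$-separated, and we choose it without reference to
$g_1,\dots,g_M$.

By Lemma~\ref{lemma:gaussian} and independence, with probability at least
$1-2^{-M}$ there are $i$ and $v\in V$ such that $\langle y,g_i\rangle\ge t$ for
all $y\in S(v)$. In that case $S(v)$ contains no balanced vector, so $v\in K$ by
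Lemma~\ref{lemma:caps}. Thus $X'$ has a nonzero difference in $K$.

By \eqref{eq:union}, with probability greater than $3/4$ this happens for all
such $X'$ at once. Proposition~\ref{prop:criterion} then gives
$d_m(K)\le15\rho_0$.
\end{proof}

\section{A dense packing with a large unit cell}\label{section:packing}

We now show that a large part of $X_0$ is $K$-separated.

\begin{proposition}\label{prop:lower}
With probability at least $1/2$,
\[
d(K)\ge\tfrac14e^{-280k}\,d_m(B).
\]
\end{proposition}

\begin{proof}
Let $L=\sqrt{k/\ell}/140$. Then $L\ge2$ by \eqref{eq:range}, and $n/L=140k$.

We begin by constructing the cells. Let $\Gamma=\lceil2L\rceil\Lambda_0$, whose
minimal distance is at least $2L$. Choose a set $C\subset\R^n$ that is maximal
among the $\Gamma$-invariant sets whose distinct points are at distance at least
$2L$. By maximality, every point of $\R^n$ is within $2L$ of $C$. Hence the
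Voronoi cell $W_c$ of each $c\in C$ satisfies
\[
c+LB\subseteq W_c\subseteq c+2LB.
\]
Shrink each cell to $W'_c=c+(1-1/L)(W_c-c)$. By convexity,
$W'_c+B\subseteq W_c$. Since the cells $W_c$ have disjoint interiors, points in
different shrunken cells are at distance at least $2$.

The union $U$ of the shrunken cells is $\Gamma$-invariant and occupies the
fraction
\[
(1-1/L)^n\ge e^{-2n/L}=e^{-280k}
\]
of space. By averaging over translations of $C$ modulo $\Gamma$, we may assume
that
\[
\rho(X_0\cap U)\ge e^{-280k}\rho(X_0).
\]
None of these choices involves $g_1,\dots,g_M$.

For $x\in X_0\cap U$, let $c(x)$ be the center of the cell containing $x$, and
define
\[
P=\{x\in X_0\cap U:|\langle x-c(x),g_i\rangle|<t/2\text{ for all $i$}\}.
\]
This set is $\Gamma$-invariant. Because $|x-c(x)|\le2L$, the probability that a
given $x\in X_0\cap U$ is omitted from $P$ is at most
\[
2M\exp\Bigl(-\frac{t^2}{32L^2}\Bigr)\le2Me^{-6\ell}=\frac4{mn}\le\frac14 .
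\]
Apply Markov's inequality to the fraction of the finitely many $\Gamma$-orbits in
$X_0\cap U$ that are omitted. With probability at least $1/2$, we get
\[
\rho(P)\ge\tfrac12\rho(X_0\cap U)\ge\tfrac14e^{-280k}d_m(B).
\]

It remains to check that $P$ is $K$-separated. Let $x$ and $x'$ be distinct
points of $P$, and let $y=x-x'$. If $|y|>\lambda$, then $y\notin K$. Otherwise
$y\in S$, and $c(x)=c(x')$ because $\lambda<2$. Then
$|\langle y,g_i\rangle|<t$ for every $i$. Hence $y$ is balanced, and by
\eqref{eq:body} it is not in the interior of $K$.
\end{proof}

We can now combine the two bounds.

\begin{theorem}\label{theorem:ball}
Let $n$ be sufficiently large, let $m\ge1$, and let $1<\lambda\le 11/10$. There
is a symmetric convex body $K$ with $B\subseteq K\subseteq\lambda B$ such that
\[
\frac{\delta(K)}{\delta_m(K)}\ \ge\
\lambda^n\exp\bigl(-300\,n^{2/3}\log^{1/3}(mn)\bigr).
\]
\end{theorem}

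\begin{proof}
As noted in Section~\ref{section:slicing}, we may assume \eqref{eq:range}. The
probabilities in Propositions~\ref{prop:upper} and~\ref{prop:lower} add up to
more than $1$, so both conclusions hold for some choice of $g_1,\dots,g_M$. For
the resulting body $K$,
\[
\frac{\delta(K)}{\delta_m(K)}=\frac{d(K)}{d_m(K)}
\ge\frac{\lambda^ne^{-280k}}{300\,mN}\ge\lambda^ne^{-300k},
\]
because $N\le2e^k$ and $600m\le e^k$.
\end{proof}

\section{The case of the cube}\label{section:cube}

The same two mechanisms give the largest possible gap when we start from the cube
$Q=[-1,1]^n$, for which $\Z^n$ is an optimal separated set. This time we enlarge
the body instead of slicing it. Given $z_1,\dots,z_M\in Q$, let
\begin{equation}\label{eq:cubebody}
Z=\conv\{\pm z_1,\dots,\pm z_M\}\qquad\text{and}\qquad K=Q+Z.
\end{equation}
Then $K$ is a symmetric polytope with
$B\subseteq Q\subseteq K\subseteq2Q\subseteq2\sqrt n\,B$.

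\subsection{The upper bound}

Blichfeldt's principle takes the place of Lemmas~\ref{lemma:crowded}
and~\ref{lemma:gaussian}.

\begin{proposition}\label{prop:cubeupper}
The points $z_1,\dots,z_M\in Q$ can be chosen so that
$d_m(K)\le30\cdot2^{-n}$.
\end{proposition}

\begin{proof}
Let $X'=\bigcup_{a=1}^{m'}(x_a+\Lambda)$ be an element of $\F$ with
$\rho(X')\ge2^{1-n}$. Let $H_a$ be the set of $z\in Q$ such that $x_a+z$ lies in
no cube $x+Q$ with $x\in X'$ and $x\ne x_a$. The sets $x_a+u+H_a$, for
$1\le a\le m'$ and $u\in\Lambda$, are pairwise disjoint. Therefore
\[
\sum_{a=1}^{m'}\vol(H_a)\le|\Lambda|=\frac{m'}{\rho(X')}
\le\frac{m'\vol(Q)}2,
\]
and $\vol(H_a)\le\vol(Q)/2$ for some $a$. If $z\in Q\setminus H_a$, then
$x_a+z\in x+Q$ for some $x\in X'$ other than $x_a$. The nonzero difference
$x-x_a$ then lies in $z+Q$.

Choose $z_1,\dots,z_M$ independently and uniformly from $Q$. Since $K$ contains
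each $z_i+Q$, the probability that $X'$ has no nonzero difference in $K$ is at
most $2^{-M}$. By \eqref{eq:union}, some choice works for all such $X'$ at once.
Now apply Proposition~\ref{prop:criterion} with $\rho_0=2^{1-n}$.
\end{proof}

\subsection{The packing}

Here the cells can be taken to be boxes, and the bound holds for every choice of
the points $z_i$.

\begin{proposition}\label{prop:cubelower}
Let $L$ be a positive integer with $12L^6\ell\le n$. For all
$z_1,\dots,z_M\in Q$, the body \eqref{eq:cubebody} satisfies
\[
d(K)\ge\tfrac12(41L)^{-n/L}.
\]
\end{proposition}

\begin{proof}
Let $c$ be the center of the box $\{1,\dots,L\}^n$. Let $T$ be the set of points
$x$ in this box such that
\[
|\langle x-c,z_i\rangle|<\frac n{2L^2}\qquad\text{for all $i$}.
\]
By Hoeffding's inequality, a uniformly random point of the box fails to be in $T$
with probability at most
\[
2M\exp\Bigl(-\frac n{2L^6}\Bigr)\le2Me^{-6\ell}=\frac4{mn}\le\frac12 .
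\]
Thus $|T|\ge L^n/2$.

The \emph{weight} of a vector is its number of nonzero coordinates. The number of
vectors in $\{0,\pm1\}^n$ of weight less than $n/L$ is at most
\[
\sum_{j\le n/L}\binom nj2^j\le(2eL)^{n/L}.
\]
Choosing points greedily gives a subset $T'\subseteq T$ with
$|T'|\ge(2eL)^{-n/L}|T|$ such that none of these vectors is a nonzero difference
of $T'$. Define
\[
P=(1+1/L)\bigl(T'+(L+1)\Z^n\bigr).
\]
Since $2e^3<41$,
\[
\rho(P)\ge\tfrac12(2eL)^{-n/L}(1+1/L)^{-2n}\ge\tfrac12(41L)^{-n/L}.
\]

We claim that $P$ is $K$-separated. Suppose $(1+1/L)y\in K$, where $y$ is a
nonzero difference of $T'+(L+1)\Z^n$. Because $K\subseteq2Q$, we have
$y\in\{0,\pm1\}^n$. Points in different translates of the box by $(L+1)\Z^n$
differ by at least $2$ in some coordinate, so $y$ is a difference of $T'$. Hence
$y$ has weight at least $n/L$, and
\begin{equation}\label{eq:small}
|\langle y,z_i\rangle|<\frac n{L^2}\qquad\text{for all $i$}.
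\end{equation}
On the other hand, write $(1+1/L)y=q+w$ with $q\in Q$ and $w\in Z$. Whenever
$y_j\ne0$, we have $y_jw_j=1+1/L-y_jq_j\ge1/L$. Summing over $j$ gives
$\langle y,w\rangle\ge n/L^2$. This contradicts \eqref{eq:small}, because $w$ is
a convex combination of the vectors $\pm z_i$.
\end{proof}

\begin{theorem}\label{theorem:cube}
Let $n$ be sufficiently large, and let $m$ and $L$ be positive integers with
$12L^6\log(mn)\le n$. There is a symmetric polytope $K$ with
$Q\subseteq K\subseteq 2Q$ such that
\[
\delta(K)\ge\tfrac12(41L)^{-n/L}
\qquad\text{and}\qquad
\delta_m(K)\le 60\cdot2^{-n}(41L)^{n/L}.
\]
\end{theorem}

\begin{proof}
Choose $K$ as in Proposition~\ref{prop:cubeupper}. Since $\vol(K)\ge2^n$,
equation \eqref{eq:delta} gives $\delta(K)\ge d(K)$, and the first inequality
follows from Proposition~\ref{prop:cubelower}. Since $\delta(K)\le1$,
\[
\delta_m(K)=\delta(K)\,\frac{d_m(K)}{d(K)}
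\le\frac{30\cdot2^{-n}}{\frac12(41L)^{-n/L}},
\]
which is the second inequality.
\end{proof}

For lattices we may take $L=\lfloor(n/(12\log n))^{1/6}\rfloor$. The factor
$(41L)^{n/L}$ is then $\exp(O(n^{5/6}\log^{7/6}n))$.

\appendix
\section{Background}\label{appendix:background}

We state here the standard results used in the proofs.

Every lattice $\Lambda\subset\R^n$ has a \emph{reduced basis} $a_1,\dots,a_n$
satisfying
\[
|a_1|\cdots|a_n|\le2^{n(n-1)/4}|\Lambda|.
\]
This goes back to Hermite; see also \cite[(1.8)]{LLL}.

The \emph{Sudakov--Fernique inequality} \cite[\S2.2]{AT} concerns two finite
families $(\zeta_v)$ and $(\eta_v)$, each of which is jointly Gaussian and
centered. If $\E(\zeta_v-\zeta_{v'})^2\ge\E(\eta_v-\eta_{v'})^2$ for all $v$ and
$v'$, then $\E\max_v\zeta_v\ge\E\max_v\eta_v$.

The following facts can be found in \cite[Chapters~2 and~3]{BLM}. The expected
maximum of $N$ independent standard normal variables is $(1+o(1))\sqrt{2\log N}$
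as $N\to\infty$. A centered Gaussian variable of variance at most $\sigma^2$
exceeds $s>0$ with probability at most $e^{-s^2/(2\sigma^2)}$. By the
\emph{Gaussian Poincar\'e inequality}, a $\lambda$-Lipschitz function of a
standard Gaussian vector has variance at most $\lambda^2$. Finally,
\emph{Hoeffding's inequality} says that a sum of $n$ independent centered random
variables, each confined to an interval of length at most $L$, has absolute value
at least $s$ with probability at most $2\exp(-2s^2/(nL^2))$.

\end{document}
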